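# Isoperimetric Functions of Groups and One-Tape Turing Machines

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sapir, Birget and Rips showed that the Dehn function of a finitely presented group is the time function of a nondeterministic one-tape Turing machine accepting its word problem. We prove two converses, each with an arbitrarily small loss in the exponent. Let $T(n)\ge n^2$ be superadditive.

1. If $T$ is the time function of such a machine, then $T^\alpha$ is the Dehn function of a finitely presented group for every rational $\alpha>1$.
2. If such a machine accepts the word problem of a finitely generated group $G$ in time $T$, then for every $\varepsilon>0$ the group $G$ is an undistorted subgroup of a finitely presented group with Dehn function at most $T^{1+\varepsilon}$.

The exponent in the second statement is optimal for each individual group. A conjecture of Chornomaz and Wagner follows as a special case. The proofs do not use $S$-machines.

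## 1. Preliminaries

Let $H$ be given by a finite presentation. The *area* of a word that is trivial in $H$ is the least number of cells in a van Kampen diagram for it. The *Dehn function* $\delta_H(n)$ is the largest area of a trivial word of length at most $n$. We write $f\preceq g$ if $f(n)\le Cg(Cn)+Cn+C$ for some constant $C$, and call $f,g$ *equivalent* if $f\preceq g\preceq f$. Dehn functions and time functions are considered up to equivalence. A nonnegative function is *superadditive* if $f(m+n)\ge f(m)+f(n)$.

All Turing machines below are nondeterministic. For an accepted word $w$, let $t(w)$ be the length of a shortest accepting computation. The *time function* $T(n)$ is the maximum of $t(w)$ over accepted words of length at most $n$. A *one-tape machine* has commands $uqv\to u'q'v'$, where $q,q'$ are states and $u,v,u',v'$ are letters or empty words. It may thus insert and delete squares next to its head, so it is the same as a machine with two stacks. Remark 3.1 deals with machines that cannot do this.

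Sapir, Birget and Rips proved that the word problem of a finitely presented group $H$ is accepted by a one-tape machine with time function equivalent to $\delta_H$ ([SBR], Theorem 1.1 and the remark following its proof). This restricts both the possible Dehn functions and the finitely generated subgroups of a group with a given Dehn function. We show that for superadditive functions $\succeq n^2$ there are no other restrictions, up to the exponent $1+\varepsilon$. The lower limit $n^2$ is natural, since a subquadratic Dehn function is linear.

**Theorem 1.1.** *Let $T(n)\ge n^2$ be superadditive. Let $G$ be a finitely generated group whose word problem is accepted by a one-tape machine in time $\preceq T$. Then for every $\varepsilon>0$, $G$ is an undistorted subgroup of a finitely presented group $H$ with $\delta_H\preceq T^{1+\varepsilon}$.*

**Theorem 1.2.** *Let $\mathcal D$ be the set of Dehn functions $\succeq n^2$, and let $\mathcal T$ be the set of time functions $\succeq n^2$ of one-tape machines. Let $\mathcal T^\alpha$ be the set of superadditive functions equivalent to $T^\alpha$ for some $T\in\mathcal T$. Then for every rational $\alpha>1$,*
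$$\mathcal T^\alpha\subseteq\mathcal D\subseteq\mathcal T .$$

Both theorems follow from the next one.

**Theorem 1.3.** *Let $G=\langle X\mid\mathcal L\rangle$, where $X$ is finite and $\mathcal L$ is accepted by a one-tape machine. Let $\alpha>1$ be rational. Give a relator $r\in\mathcal L$ the price $(t(r)+|r|^2)^\alpha$. Then $G$ is an undistorted subgroup of a finitely presented group $H$ with the following properties.*

1. *Suppose that $f(n)\ge n^{2\alpha}$ is superadditive and that every word of length $n$ trivial in $G$ has a diagram over $\mathcal L$ of total price at most $f(n)$. Then $\delta_H\preceq f$.*
2. *If a word over $X$ has area $A$ in $H$, then it is a consequence of the relators $r\in\mathcal L$ with $t(r)^\alpha\le A$.*

Here are some consequences. The first determines the best isoperimetric exponent in a Higman embedding of any given group.

**Corollary 1.1.** *For a finitely generated group $G$ and a real number $d\ge2$ the following are equivalent.*

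1. *For every $\varepsilon>0$, $G$ embeds in a finitely presented group with Dehn function $\preceq n^{d+\varepsilon}$.*
2. *For every $\varepsilon>0$, the word problem of $G$ is accepted by a one-tape machine in time $\preceq n^{d+\varepsilon}$.*

**Proof.** Combine Theorem 1.1 with the result of [SBR] quoted above. $\Box$

**Corollary 1.2** (Conjecture 2.3 of [CW]). *Suppose that the word problem of $G$ is accepted by a multi-tape machine in time at most $T(n)$, where $T(n)\ge n$ and $T^2$ is superadditive. Then for every $\varepsilon>0$, $G$ is an undistorted subgroup of a finitely presented group with Dehn function $\preceq T^{2+\varepsilon}$.*

**Proof.** A one-tape machine simulates the given machine in time $O(T^2)$. $\Box$

For example, every finitely generated subgroup of $GL_k(\mathbb Z)$ embeds in a group with Dehn function $\preceq n^{2+\varepsilon}$, because $n$ generators can be multiplied in time $n^{1+o(1)}$.

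**Corollary 1.3.** *If $\delta\succeq n^2$ is a superadditive Dehn function, then so is $\delta^\alpha$ for every rational $\alpha>1$.*

**Proof.** Apply the two inclusions of Theorem 1.2. $\Box$

We do not reach the endpoints $\varepsilon=0$ and $\alpha=1$. As in [SBR], superadditivity remains a hypothesis. Without it we obtain a group with $T^\alpha\preceq\delta_H\preceq nT^\alpha$ (Section 11).

The argument goes as follows. The computation graph of a one-tape machine is planar, so a computation of length $t$ can be certified by a tiled square of area about $t$ (Section 3). A square is tileable if it splits into $K^2$ tileable squares. We express this implication by a group relation that uses each premise twenty times (Section 10). Thus each level of subdivision loses a factor independent of $K$, and for large $K$ the loss in the exponent is small.

There are infinitely many such relations, but they follow finitely many patterns. Sections 4–9 embed any presentation of this kind in a finite one. We cut each relator into faces labelled by long code words. Length-preserving transducers conjugate every face word to a *blank* word, which carries no information except its length. Blank words are then cut into shorter blank words. Since no stable letter changes lengths, Dehn's algorithm gives the upper bound.

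## 2. History

Earlier results were stated for multi-tape machines; in this paragraph $T$ denotes multi-tape time. The paper [SBR] realized $T^4$ as a Dehn function whenever it is superadditive. Birget, Ol'shanskii, Rips and Sapir [BORS] embedded a group with word problem in time $T$ into a group with Dehn function $\preceq n^2T(n^2)^4$. Chornomaz and Wagner [CW] lowered this to $n^2T(n^2)^{2+\varepsilon}$. Wagner [W] obtained $n^4+T^{2+\varepsilon}$ for superadditive $T$ and announced a further refinement. Many Dehn functions between $n^2$ and $n^4$ were constructed in [BB], [BBFS] and [O].

The general theorems among these use $S$-machines. There a computation becomes a diagram whose height is its time and whose width is its space, and this accounts for the exponent 2. Our diagrams follow the planar structure of the computation instead of listing its configurations.

Several ingredients are borrowed.

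- Repeating a word in many disjoint alphabets to obtain small cancellation goes back to the hubs of [SBR].
- Graphical small cancellation is due to Gromov [Gro], Ollivier [Oll] and Gruber [Gru].
- The link between bireversible automata and square complexes is developed in [GM]. Our automaton is of the lamplighter type studied in [BDR] and [SS].
- The recursive filling of blank words resembles the snowflake diagrams of [BBFS].
- Relations that kill one element when another is trivial go back to Rabin [R].
- Section 3 uses the layout theorem of Leiserson [L] and Valiant [V], and macro-tiles as in [DRS].

## 3. Turing Machines and Tilings

A *tile* is a unit square with coloured sides. Tiles are not rotated or reflected, and in a tiling adjacent sides have the same colour.

**Lemma 3.1.** *Let $M$ be a one-tape machine with input alphabet $\Sigma$, and let $\theta\in(0,2)$ be rational. There are a constant $C$ and a finite set of tiles, whose colours include $\Sigma$ and three further colours $\mathsf l,\mathsf r,\mathsf t$, with the following properties.*

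*Call a word $u$ of $m$ colours* tileable *if the $m\times m$ square has a tiling with $u$ on the bottom and the constant colours $\mathsf l,\mathsf r,\mathsf t$ on the left, right and top. Let $\bar u$ be obtained from $u$ by deleting the colours outside $\Sigma$.*

*(a) If $u$ is tileable and $\bar u$ is nonempty, then $\bar u$ is accepted and $t(\bar u)\le m^\theta$.*

*(b) If $w$ is a nonempty accepted word and $m$ is a power of $2$ with $m^\theta\ge C(t(w)+|w|^2)$, then $w=\bar u$ for a tileable word $u$ of length $m$.*

**Proof.** Replace $M$ by a machine $M'$ with two initially empty stacks. In its first $n+1$ steps it reads $w=w_1\dots w_n$ and an end marker $w_{n+1}$, storing them in a stack. It then simulates $M$ and finally empties both stacks. Each step pushes or pops at most one symbol. The shortest accepting computation has length between $t(w)$ and $O(t(w)+n)$.

*Messages.* We use control messages $(i,q,j_1,j_2)$, stack messages $(i,k,a,j)$ and input messages $(i,a)$. An *event* has a number $i\ge1$ and a command of $M'$ leading from a state $q$ to a state $q'$. It consumes $(i-1,q,j_1,j_2)$ and emits $(i,q',j_1',j_2')$. Here $j_k'=j_k$, except as follows.

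- If the command pushes $a$ onto stack $k$, then the event also emits $(i,k,a,j_k)$, and $j_k'=i$.
- If the command pops $a$ from stack $k$, then the event also consumes $(j_k,k,a,j)$, and $j'_k=j$.

If the command reads $a$, then the event also consumes $(i,a)$.

Take a finite family of events. Add the messages $(0,q_{\rm start},0,0)$ and $(i,w_i)$, $1\le i\le n+1$, to the emitted ones, and add a final message $(t,q_{\rm acc},0,0)$ to the consumed ones. Call the family *balanced* if the two multisets coincide.

An accepting computation of length $t$ gives a balanced family. Conversely, in a balanced family, counting control messages shows that there is exactly one event with each number $1,\dots,t$, and there are no others. So a stack message is determined by its first entry. By induction on $i$, the pointer $j_k$ is the step at which the current top of stack $k$ was pushed, or $0$ if the stack is empty, and every pop is legal. The events therefore form an accepting computation for $w$.

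*Layout.* Join two events when a message passes between them. This graph has degrees at most 3. It is planar: put the events on a line, and draw the messages of one stack above the line and those of the other below it.

By [L], [V], a planar graph with $t$ vertices and degrees at most 4 can be drawn in a square grid of side $O(\sqrt t\log t)$, with vertices at grid points and edges along edge-disjoint paths that may cross. Adding $O(1)$ rows and columns for each of the other $n+3$ messages, we route the input messages from the bottom row, in their order, the initial message from the lower left corner, and the final message to the upper left corner. The side is now $O(\sqrt t\log t+n)$, and each grid edge carries $O(1)$ messages. Any larger grid will also do.

*Tiles.* We replace each grid point by a block of tiles. The tiles have four layers.

1. The colours $\mathsf l,\mathsf r,\mathsf t$ occur only on the left, right and top sides of tiles, respectively. The bottom colours of special *first-row tiles* are the letters of $\Sigma$ and a padding colour. These colours occur nowhere else, and first-row tiles are horizontally adjacent only to each other. So if $\bar u$ is nonempty, the tiles recognize all four sides of the square.
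2. Horizontal and vertical lines, including those four sides, cut the square into blocks. A diagonal must join opposite corners of each block. Hence the blocks are squares with a common side $b$. A letter of $\Sigma$ may occur only under the first tile of a block.
3. Each row carries its number in binary, starting at the left side. The carry is passed along the row.
4. Each side shared by two blocks carries a binary string. Signals, turning at the diagonal when necessary, copy the data on the sides of a block to its bottom row. The rows of the block are successive configurations of a fixed machine, which starts from the contents of that row and must accept.

The strings list the messages crossing a side in each direction. In the bottom row of blocks they also record the number of letters of $\Sigma$ to the left, so that these blocks can emit the input messages, the rightmost one emitting the end marker. The lower left block emits the initial message. The upper left block consumes one final message and checks that $t\le h^\theta$, where $h\le m$ is the row number it reads. Each block may guess one event. It verifies that the messages entering or emitted are exactly those leaving or consumed.

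Summing these identities over all blocks gives a balanced family, which proves (a).

In (b), all strings have length $O(\log m)$ and all checks take polynomial time. So $b$ can be a power of 2 of size $(\log m)^{O(1)}$. Since $\theta<2$, the layout fits in a grid of side $m/b$ when $C$ is large. $\Box$

**Remark 3.1.** A one-tape machine that cannot insert or delete squares can guess such a tiling row by row in time $O(m^2)$. Taking $\theta$ close to 2, we see that Corollary 1.1 holds for these machines too.

## 4. Some Basic Definitions

Let $Y$ be a graph, possibly infinite and disconnected, whose oriented edges are labelled by letters of an alphabet $\mathcal A$. Put
$$G(Y)=\langle\mathcal A\mid\text{labels of closed paths in }Y\rangle .$$
A path is a *piece* if its label can be read along two paths that are not related by a label-preserving automorphism of $Y$. The graph satisfies $Gr'(\lambda)$ if reduced paths have reduced labels and every piece in a simple cycle $\gamma$ is shorter than $\lambda|\gamma|$.

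We use the following known facts about $Gr'(1/6)$ graphs; see [Gru, §2] and [GS, §2].

- **(G1)** Every trivial word has a diagram in which each cell is labelled by a simple cycle of $Y$ and each interior arc is a piece.
- **(G2)** (Greendlinger's lemma.) Every nonempty reduced trivial word contains the label of a path $p$ such that $pq$ is a simple cycle and $q$ is a product of at most three pieces.
- **(G3)** (Strebel [St].) Let a diagram as in (G1) be a disc bounded by two reduced paths, its sides. Suppose that each cell meeting the boundary in a single arc contained in one side has at least four interior arcs. Then the boundary of every cell consists of a subpath of one side, at most one interior arc, a subpath of the other side, and at most one interior arc.
- **(G4)** Each component of $Y$ embeds isometrically in the Cayley graph of $G(Y)$.

For $\mathcal B\subseteq\mathcal A$, let $Y_{\mathcal B}$ be the subgraph formed by the edges with labels in $\mathcal B$. An *excursion* from a component $Z$ of $Y_{\mathcal B}$ is a simple path or simple cycle whose ends lie in $Z$ and which is otherwise disjoint from $Z$. We call $\mathcal B$ *convex* if the ends of every excursion $q$ from a component $Z$ are at distance at most $\frac34|q|$ in $Z$.

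**Lemma 4.1.** *Suppose that $Y$ satisfies $Gr'(1/6)$ and that no excursion is a product of at most three pieces. Then the subgroup $\langle\mathcal B\rangle$ of $G(Y)$ is presented by the labels of closed paths in $Y_{\mathcal B}$.*

**Proof.** Otherwise take a shortest $\mathcal B$-word that is trivial in $G(Y)$ but is not a consequence of these labels. Let $p,q$ be as in (G2). The path $p$ lies in a component $Z$ of $Y_{\mathcal B}$. The path $q$ contains no excursion, so it lies in $Z$ too. Replacing $p$ by $q^{-1}$ gives a shorter such word, a contradiction. $\Box$

Call a word *irreducible* if it is freely reduced and contains no label of a subpath $p$ of a simple cycle $\gamma$ with $|p|>0.55|\gamma|$.

**Lemma 4.2.** *Let $Y$ satisfy $Gr'(1/100)$ and let $\mathcal B$ be convex. Then the conclusion of Lemma 4.1 holds. Moreover, every irreducible word representing an element of $\langle\mathcal B\rangle$ is a $\mathcal B$-word.*

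**Proof.** An excursion $q$ from $Z$ and a geodesic in $Z$ form a simple cycle $\gamma_q$ with $|q|\ge\frac47|\gamma_q|$. So Lemma 4.1 applies. Convexity also shows that geodesics of $Z$ are geodesics of $Y$.

Let $w$ be irreducible, and let $v$ be a shortest $\mathcal B$-word equal to $w$ in $G(Y)$. Take a diagram for $wv^{-1}$ as in (G1). Neither word has a nonempty trivial subword. Hence each disc component is bounded by a subpath of $w$ and a subpath of $v$.

An arc of a cell lying on $w$ takes up at most $0.55$ of its perimeter. An arc lying on $v$ lifts to a geodesic, so it takes up at most one half. Thus (G3) applies. The boundary of each cell has the form $p_wap_vb$, where $p_w$ lies on $w$, $p_v$ lies on $v$, and $a,b$ are pieces or empty. The path $p_v$ is nonempty, since $0.55+0.02<1$.

Lift this boundary to $Y$, and let $Z$ be the component containing $p_v$. If the lift leaves $Z$, then $bp_wa$ contains an excursion $q$. In that case $w$ contains a part of $\gamma_q$ of length greater than
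$$\left(\tfrac47-\tfrac2{100}\right)|\gamma_q|>0.55|\gamma_q|,$$
which is impossible. So every cell is labelled by a $\mathcal B$-word. Each edge of $w$ lies on a cell or on $v$, and the lemma follows. $\Box$

A *transducer* from $\mathcal B$ to $\mathcal B'$ is a finite set of new letters, called *states*, together with relations
$$sb=b's'\qquad(s,s'\text{ states},\ b\in\mathcal B,\ b'\in\mathcal B').$$
We require that each possible value of each of the pairs $(s,b)$, $(s',b)$, $(s,b')$, $(s',b')$ occur in exactly one relation. Then a state $s$ and a $\mathcal B$-word $v$ determine a *row* of $|v|$ cells showing that $sv=v's'$, where $|v'|=|v|$. The pair $(s,v')$ also determines the row.

The transducer is *compatible* with presentations $\langle\mathcal B\mid\mathcal R\rangle$ and $\langle\mathcal B'\mid\mathcal R'\rangle$ if in every row $v\in\mathcal R$ is equivalent to $v'\in\mathcal R'$, and these conditions imply $s=s'$. A transducer with one state is a stable letter that renames the letters. We also allow such a *renaming* to invert some letters.

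**Lemma 4.3.** *Let $\Gamma$ be generated by $\mathcal A$. Let $H$ be obtained by adjoining transducers between subsets of $\mathcal A$, each compatible with presentations of the corresponding subgroups of $\Gamma$. Then $\Gamma$ embeds in $H$.*

*If a word contains states and represents an element of $\Gamma$, then it has a subword $sws'^{-1}$ or $s^{-1}ws'$, where $w$ is an $\mathcal A$-word with the following property. In the first case $w\in\langle\mathcal B\rangle$, and every $\mathcal B$-word $v$ equal to $w$ has a row $sv=v's'$. In the second case the symmetric statement holds for $\mathcal B'$.*

**Proof.** Take the graph whose vertices are the states of a transducer and whose edges are its relations. It covers the rose on $\mathcal B$ and the rose on $\mathcal B'$. By compatibility, attaching cells along the lifts of the relators gives a complex $E$ covering both presentation complexes. So the two maps from $E$ to a presentation complex of $\Gamma$ are $\pi_1$-injective on each component.

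Attach $E\times[0,1]$ along these maps, for each transducer. The result is a graph of spaces with fundamental group $H$, and its universal cover is a tree of spaces [SW]. In particular, $\Gamma$ embeds. The given word projects to a closed path in the tree. A backtrack of this path gives the required subword. $\Box$

## 5. Blank Meshes

In Sections 5–9 we fix an integer $K\ge2$ and an even integer $\Lambda\ge10^5K^2$. Put
$$N=10^4K,\qquad \beta=\log_K\Lambda>2 .$$
The numbers $m=1,K,K^2,\dots$ are called *scales*.

A *shape* $\omega$ is a family of cyclic words, indexed by scales, of the form
$$\omega_m=z_1a_1^{d_1m}z_2a_2^{d_2m}\cdots z_ka_k^{d_km},\qquad k\ge3N,\quad d_i\in\{1,K\}.$$
Each $z_i$ consists of one or two letters, called *separators*. The separators and the letters $a_i$ are all distinct. The powers of the $a_i$ are the *blocks*. We identify shapes that differ by a renaming.

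We fill $\omega_m$ by a planar graph, the *mesh of scale $m$*. Its combinatorial structure and its alphabet will not depend on $m$.

Cut a cycle labelled $\omega_m$ into $J=\sum d_i$ *short arcs*. Each has $m$ block letters and at most one separator at each end. Join the cut points by *radial arcs* to the boundary vertices $c_1,\dots,c_J$ of a triangulated disc $D$. This creates $J$ quadrilateral faces.

To construct $D$, put $h=N/4$ and $J'=\lceil J/h\rceil\ge12$. Inside the cycle $c_1\dots c_J$ draw $J'$ concentric cycles with $J'$ vertices each, and cone off the innermost one. Give the vertices of each cycle equally spaced coordinates in $\mathbb R/J\mathbb Z$. Triangulate the annuli, without new vertices or multiple edges, so that the coordinates of adjacent vertices differ by at most $h$. The disc has $J+2J'^2$ triangles. Considering separately the paths through the centre, we get:

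$(*)$ If a path of $e$ edges in $D$ joins $c_i$ to $c_j$, then the cyclic distance between $i$ and $j$ is at most $eh$.

The radial arcs and the edges of $D$ are the *long arcs*. Subdivide each and label it by a word $\kappa_0a_1^m\kappa_1\cdots a_N^m\kappa_N$ in letters used for this arc only. Its length is $L=N(m+1)+1$.

Each inner face is labelled by a shape with all $d_i=1$ and with $3N$ or $3N+1$ blocks. There are finitely many shapes of this kind, and we call them *standard*.

For a standard shape $\sigma$, let $\sigma^+$ be obtained by replacing every $d_i$ by $K$. Thus $\sigma^+_m$ is a copy of $\sigma_{Km}$. For $\sigma^+$ we have $J\le4NK$ and $J'\le16K$. So the number of inner faces is an even number
$$2J+2J'^2\le10^5K^2 .$$
Before labelling, we repeatedly split a triangle of $D$ into three, until **the mesh of $\sigma^+$ has exactly $\Lambda$ inner faces**. Property $(*)$ is preserved.

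Let $Y(\omega)$ be the disjoint union of the meshes of $\omega$ of all scales. If $\omega=\sigma^+$, we add one more component: a cycle labelled by the *base word* $\sigma^+_{1/K}$, whose blocks have length 1.

The outer face counts as a face. The *words of a face* are its labels at all scales. The base word is included among the words of the outer face. The *alphabet of a face* consists of the letters in its words.

**Lemma 5.1.** *The graph $Y(\omega)$ satisfies $Gr'(1/100)$. The alphabet of each face is convex, and the subgroup it generates is presented by the words of that face.*

**Proof.** Each separator labels one edge in each mesh. Suppose that a reduced path has label $\kappa^{\pm1}a^e\kappa'^{\pm1}$, where $\kappa,\kappa'$ are separators and $e\ne0$. The ratio $e/m$ is determined by these three letters, so the label determines the scale and the path. This includes the base cycle, with $m=1/K$.

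A reduced path not determined by its label therefore consists of parts of at most two blocks and at most two separators. Its length is at most $4Km$. Every cycle has length at least $Nm$, which gives $Gr'(1/100)$.

An excursion from the outer cycle consists of two radial arcs and $e$ edges of $D$. By $(*)$, its ends are at distance at most $eh(m+2)\le\frac38eL$ in that cycle.

For an inner face, the component $Z$ in the mesh of scale $m$ is the boundary of the face. If the face is a quadrilateral, $Z$ also contains the rest of the block that meets its short arc. The ends of an excursion are at distance at most $L+Km+2\le\frac32L$ in $Z$. The excursion either contains two long arcs or is the remainder of the outer cycle. In both cases its length is at least $2L$. A component in the base cycle has at most three edges and is clearly convex.

The last assertion follows from Lemma 4.2. $\Box$

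For the lower bound we need to know what happens when some faces are omitted.

**Lemma 5.2.** *Let $\mathcal F$ be any set of face words of $Y(\omega)$. Suppose that a word $v$ in the alphabet of a face $c$ is a consequence of $\mathcal F$. Then $v$ is a consequence of those words of $c$ that either belong to $\mathcal F$, or come from a mesh all of whose other face words belong to $\mathcal F$.*

**Proof.** Regard each mesh as a cell decomposition of a sphere. Remove the open faces whose words are not in $\mathcal F$, and take the 1-skeleton of the universal cover. Keep the base cycle if its word is in $\mathcal F$, and otherwise unroll it to a line. The union $\widetilde Y$ of these graphs defines the group with relators $\mathcal F$.

The covers are regular, so pieces of scale $m$ still have length at most $4Km$. A cycle or an excursion in $\widetilde Y$ projects to a reduced path that contains a long arc or all but at most $Km+2$ edges of the outer (or base) cycle. Its length is thus at least $Nm$. Hence Lemma 4.1 applies to $\widetilde Y$ and the alphabet of $c$.

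Finally, in a sphere with holes, the boundary of a face is null-homotopic if that face is not a hole or is the only hole. Otherwise it has infinite order. $\Box$

## 6. Schemes

Fix a finite field $\mathbb F$ of odd order. A *string of scale $m$* is a word of length $m$ over $\mathbb F$. A *schematic presentation* consists of the following data.

1. Finitely many symbols $y$, each with an arity $r\ge1$. The generators are the expressions $y(u_1,\dots,u_r)$, where the $u_i$ are strings of a common scale. This scale is the *weight* of the generator. The weight of a word is the sum of the weights of its letters.
2. Finitely many *schemes*. A scheme in variables $\xi_1,\dots,\xi_k$, $k\ge1$, is a nonempty group word in expressions $y(e_1,\dots,e_r)$. In each expression, either every $e_i$ is a variable or a constant from $\mathbb F$, or every $e_i$ is a concatenation of $K$ distinct variables.
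3. Finitely many *extra relators*.

An *instance of scale $m$* of a scheme is obtained by substituting strings of scale $m$ for the variables and repeating each constant $m$ times. The relators of the presentation are all instances and the extra relators. An instance of scale $m$ has *cost* $m^\beta$, and an extra relator has cost 1. The cost of a trivial word is the least total cost of a diagram for it.

**Proposition 6.1.** *Let $P$ have a schematic presentation. There are a finitely presented group $H$ and a substitution $w\mapsto[w]$ inducing an embedding $P\to H$, with the following properties.*

1. *Every $g\in P$ is represented by a word of weight $O(|g|_H)$.*
2. *If $f(n)\ge n^\beta$ is superadditive and every trivial word of weight $n$ has cost at most $f(n)$, then $\delta_H\preceq f$.*
3. *If $[w]$ has area $A$, then $w$ is a consequence of the extra relators and the instances of cost at most $A$.*

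The proof ends in Section 9. We first associate a labelled graph with $P$.

Define a permutation $u\mapsto u^\circ$ of the positions in a string. At scale 1, put $u^\circ=u$. If $u_1,\dots,u_K$ have the same scale, then $(u_1\cdots u_K)^\circ$ is the *interleaving* of $u_1^\circ,\dots,u_K^\circ$: it lists their first letters, then their second letters, and so on.

An *arc type* of arity $r$ with $\nu$ periods has its own alphabet. This consists of separators $\kappa_0,\dots,\kappa_{2r\nu}$ and $2r\nu$ copies of $\mathbb F$. The *code* of $(u_1,\dots,u_r)$ begins with
$$\kappa_0\,u_1^\circ\,\kappa_1\,(u_1^\circ)^{-1}\,\kappa_2\cdots\kappa_{2r-2}\,u_r^\circ\,\kappa_{2r-1}\,(u_r^\circ)^{-1}\,\kappa_{2r}.$$
This subword is the first *period*. The pattern is repeated $\nu$ times in all, with consecutive periods sharing a separator. Each block $(u_i^\circ)^{\pm1}$ is written in its own copy of $\mathbb F$. The code has length $2r\nu(m+1)+1$ at scale $m$, and any one period determines the tuple.

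Let $\nu$ be a large integer, to be fixed in Lemma 6.2. We build a graph $\widehat Y$ in two steps.

First take the Cayley graph of $P$, and call its vertices *original*. Divide each edge labelled $y(u_1,\dots,u_r)$ into eleven *short arcs*. Label them by the codes of $(u_1,\dots,u_r)$ in eleven types assigned to $y$, each with $\nu$ periods. The product of these labels is $[y(u_1,\dots,u_r)]$.

Next, for each original vertex, each scheme and each substitution for its variables, take the closed path that reads the instance from that vertex. Let it have $J$ short arcs. Attach a *mesh* along it, consisting of a new cycle $c_1\dots c_J$, radial arcs from the successive vertices of the path to the $c_i$, and a new centre joined to all the $c_i$. The new arcs are *long*. Each gets a type of its own, depending only on the scheme and on its position in the mesh. It is labelled by the code of the values of all the variables, with $10Kr_0\nu$ periods, where $r_0$ is the largest arity of a symbol.

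The long arcs of a mesh have equal length, at least ten times that of any short arc on its boundary. The group $P$ acts freely on the vertices of $\widehat Y$, and transitively on the arcs with a given label.

A *face type* $\tau$ is a scheme together with the position of a face in its mesh. Its three or four arcs have distinct types. Let $\mathcal B_\tau$ be the union of their alphabets. The labels of faces of type $\tau$ are the *$\tau$-words*. A $\tau$-word is *blank* if all variables are zero strings. Let $\mathcal B_\tau^0$ be the set of letters in blank $\tau$-words.

Let $\mathcal B$ be $\mathcal B_\tau$ or $\mathcal B^0_\tau$, and let $\widehat Y_{\mathcal B}$ be the union of the arcs labelled by $\mathcal B$-words. If $\tau$ is triangular, its components are single triangles. If $\tau$ is quadrilateral, call a short arc together with all the quadrilaterals of $\widehat Y_{\mathcal B}$ containing it a *book*; the short arc is its *spine*. Each component is then a book, or a union of books meeting at one original vertex. In all cases the fundamental groups of the components are generated by faces.

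**Lemma 6.1.** *Let $Z$ be a component of $\widehat Y_{\mathcal B}$. If a path $q$ has its ends in $Z$ and contains no arc of $Z$, then its ends are at distance at most $0.65|q|$ in $Z$.*

**Proof.** By splitting and shortening $q$, we may assume that it is simple, has distinct ends, and meets $Z$ only at its ends.

If an end of $q$ is a new vertex of a mesh whose long arcs have length $L$, then the two arcs of $q$ nearest to that end are long arcs of the mesh. If both ends are new vertices of the same mesh, their distance is $L\le|q|/2$. This settles the case of triangles.

In the remaining cases, let $o$ be the original vertex of $Z$ if there is one, and an end of the spine otherwise. Let $x\ne o$ be an end of $q$.

If $x$ is a new vertex of a mesh, then $d_Z(x,o)\le1.1L$. This is $0.55$ times the length of the two arcs just mentioned.

Otherwise $x$ is an end of a spine of some length $\ell$, and $d_Z(x,o)=\ell$. Consider the Cayley edge containing the spine. The path $q$ contains either its other ten short arcs or a long arc of a mesh attached along it. Hence $\ell\le0.1|q|$.

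Now add the estimates for the two ends. If both are new vertices, they lie in different meshes, so the four arcs involved are distinct. $\Box$

Arcs of one type with a common initial vertex have labels that diverge within the first period. Fold their common initial segments, and do the same at terminal vertices. The resulting graph $Y_P$ has a reduced labelling and defines the same group as $\widehat Y$.

**Lemma 6.2.** *For large $\nu$, the graph $Y_P$ satisfies $Gr'(1/100)$, and all the alphabets $\mathcal B_\tau$ and $\mathcal B^0_\tau$ are convex. The subgroups they generate are presented by the $\tau$-words and by the blank $\tau$-words, respectively.*

**Proof.** Folding replaces a neighbourhood of each vertex by a tree, and affects only the first and last periods of each arc. So a simple cycle $\gamma$ of $Y_P$ comes from a closed path $\hat\gamma$ in $\widehat Y$ that uses no arc twice, by cancelling less than one period at each end of each arc.

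A path containing a whole middle period is determined by its label, up to the action of $P$. A piece in $\gamma$ therefore meets at most two arcs, and at most two periods of each. Its length is $O(1/\nu)|\gamma|$, with an absolute constant. This proves the first assertion.

Let $q$ be an excursion for $\mathcal B$, let $p$ be a geodesic in the corresponding component joining its ends, and put $\gamma=pq$. The first and last edges of $q$ have labels outside $\mathcal B$. So if an arc of $\hat\gamma$ belongs to $\widehat Y_{\mathcal B}$, its uncancelled part lies wholly in $p$ or wholly in $q$. Any other arc has a letter outside $\mathcal B$ in each period.

It follows that $\hat\gamma=\hat p\hat q$, where $\hat p$ is a possibly empty path in a component $Z$ of $\widehat Y_{\mathcal B}$ and $\hat q$ contains no arc of $Z$. Moreover $p$ and the image of $\hat p$ differ only by $\mathcal B$-labelled end segments, each shorter than two periods of an end arc of $\hat q$. Since $p$ is geodesic and folding does not increase distances, Lemma 6.1 gives
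$$|p|\le(0.65+O(1/\nu))|\hat q|,\qquad |q|\ge(1-O(1/\nu))|\hat q| .$$
So $\mathcal B$ is convex for large $\nu$.

Every cycle labelled over $\mathcal B$ comes from $\widehat Y_{\mathcal B}$. The last assertion therefore follows from Lemma 4.2. $\Box$

We also take $\nu\ge N$. Then the blank $\tau$-words form a shape, which we denote by $\omega(\tau)$.

## 7. The Group Presentation

Let $Y$ be the disjoint union of $Y_P$, the graphs $Y(\omega(\tau))$ for all face types $\tau$, and the graphs $Y(\sigma^+)$ for all standard shapes $\sigma$. We write these finitely many graphs in disjoint alphabets. Then $Y$ satisfies $Gr'(1/100)$ over a finite alphabet. Put $\Gamma=G(Y)$. The group $H$ is obtained by adjoining three kinds of transducers.

**(T1)** For each $\tau$ we take a transducer from $\mathcal B_\tau$ to itself. If the scheme has variables $\xi_1,\dots,\xi_k$, the states form a copy of $\mathbb F^k$. Separators and letters of constant blocks commute with all states.

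Every other block of a $\tau$-word encodes a variable or a concatenation of distinct variables, say $\xi_{i_1}\cdots\xi_{i_d}$ with $d\in\{1,K\}$. For a letter $x$ in the copy of $\mathbb F$ belonging to this block, we impose $sx=x's'$. Here
$$x'=x+s_{i_1},\qquad (s'_{i_1},\dots,s'_{i_d})=(s_{i_2},\dots,s_{i_d},\,x-s_{i_1}),$$
and the other coordinates of the state do not change. Since $x-s_{i_1}=x'-2s_{i_1}$ and $2\ne0$ in $\mathbb F$, the map $s\mapsto s'$ is bijective both for fixed $x$ and for fixed $x'$. So this is a transducer.

**(T2)** For each $\tau$ we take the renaming from $\mathcal B^0_\tau$ to the alphabet of the outer face of $Y(\omega(\tau))$.

**(T3)** For each inner face of each graph $Y(\omega)$ occurring in $Y$, of standard shape $\sigma$, we take the renaming from its alphabet to that of the outer face of $Y(\sigma^+)$. It sends the face word of scale $m$ to $\sigma^+_{m/K}$.

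**Lemma 7.1.** *The transducer (T1) is compatible with the set of $\tau$-words of each scale. Every $\tau$-word of scale $m$ is conjugated to the blank one by $m$ rows.*

**Proof.** Identify $\xi_i^\circ$ with an element $U_i$ of $\mathbb F[z]/(z^m)$. First suppose that $d=1$. The generating series $S$ of the successive values of the $i$-th state coordinate satisfies $S=s_i+z(U_i-S)$. So the output is
$$U_i+S=\rho U_i+\frac{s_i}{1+z},\qquad\text{where }\rho=1+\frac z{1+z}.\tag{1}$$
If $d=K$, the rotation of coordinates applies the same map to each of the interleaved strings.

Each block $u^\circ$ is followed by a block $(u^\circ)^{-1}$, which restores the state. So a state $s$ returns to itself along each arc, and it replaces every $U_i$ by (1). As $\rho$ is a unit, this permutes the $\tau$-words of scale $m$.

After $m$ rows, $U_i$ becomes $\rho^mU_i+(1+z)^{-1}\sum_{j<m}c_j\rho^j$. The coefficients $c_j\in\mathbb F$ can be chosen freely, and independently for different $i$. Since $\rho-1$ is $z$ times a unit, the powers $1,\rho,\dots,\rho^{m-1}$ span $\mathbb F[z]/(z^m)$. So all the results can be made zero. $\Box$

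By Lemmas 5.1, 6.2 and 7.1, all our transducers satisfy the hypothesis of Lemma 4.3. In particular, $\Gamma$ embeds in $H$.

Let $\mathcal P$ be the **finite** presentation on the generators of $H$ whose relators are the transducer relations, the base words, and the words $[r]$ for the extra relators $r$. All areas below refer to $\mathcal P$.

**Lemma 7.2.** *The presentation $\mathcal P$ defines $H$. Every face word of scale $m$ has area $O(m^\beta)$. If $f$ is as in Proposition 6.1(2), there is a constant $C$ such that the label of every simple cycle $\gamma$ of $Y$ has area at most $Cf(C|\gamma|)$.*

**Proof.** Let $a_j$ be the largest area of an inner face word of scale $K^j$ in the graphs $Y(\omega)$. For $j=0$, a row of (T3) turns such a word into a base word. For $j>0$, it turns it into the outer word of a mesh with $\Lambda$ inner faces of scale $K^{j-1}$. Thus
$$a_0=O(1),\qquad a_j\le\Lambda a_{j-1}+O(K^j),$$
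and $a_j=O(\Lambda^j)=O(K^{j\beta})$. The same bound follows for every simple cycle in these meshes. By (T2) it holds for blank $\tau$-words. Lemma 7.1 extends it to all $\tau$-words, at an additional area $O(m^2)$. So if $r$ is an instance of scale $m$, then $[r]$ has area $O(m^\beta)$.

Let $\gamma$ be a simple cycle of $Y_P$, and let $\hat\gamma$ be as in Lemma 6.2, so that $|\hat\gamma|\le2|\gamma|$. If $\hat\gamma$ lies inside one mesh, we are done. Otherwise each passage of $\hat\gamma$ through the interior of a mesh of scale $m$ has length at least $m$. Using $O(1)$ faces, we can replace it by a path of length $O(m)$ on the boundary of the mesh.

After spending area $O(|\gamma|^\beta)$ in this way, we have a closed path of length $O(|\gamma|)$ in the subdivided Cayley graph. Its label is freely conjugate to $[w]$, where $w$ is a trivial word of weight $O(|\gamma|)$. The area of $[w]$ is at most a constant times the cost of $w$.

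This proves the estimate. It also shows that all relators of $\Gamma$ follow from $\mathcal P$. $\Box$

## 8. The Upper Bound

We prove parts 1 and 2 of Proposition 6.1. Let $W$ be a word in the generators of $H$ that represents an element of $\Gamma$. Apply the following moves as long as possible.

1. Cancel two adjacent inverse letters.
2. If $pq$ is a simple cycle $\gamma$ of $Y$ with $|p|>0.55|\gamma|$, replace the label of $p$ by the label of $q^{-1}$. The length drops by more than $|\gamma|/10$.
3. If $sv=v's'$ is a row, replace $svs'^{-1}$ by $v'$, or $s^{-1}v's'$ by $v$. The length drops by 2.

**Lemma 8.1.** *The process ends with an irreducible word without states.*

**Proof.** If moves 1 and 2 do not apply, every subword without states is irreducible. Suppose that states remain. Lemma 4.3 gives a subword, say $sws'^{-1}$, with $w\in\langle\mathcal B\rangle$. The alphabet $\mathcal B$ is convex, so $w$ is a $\mathcal B$-word by Lemma 4.2. Hence move 3 applies. $\Box$

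Suppose that $W$ is trivial and has length $n$. By (G2) the final word is empty. The moves of the third kind use at most $n^2$ cells in total. The cycles $\gamma_i$ used in moves of the second kind satisfy $\sum|\gamma_i|\le10n$. By Lemma 7.2 and superadditivity,
$$\operatorname{area}(W)\le n^2+\sum_iCf(C|\gamma_i|)\le n^2+Cf(10Cn).$$
This proves part 2.

No move increases length, so $\Gamma$ is isometrically embedded in $H$. By (G4), the length in $H$ of the image of $g\in P$ is the distance from $1$ to $g$ in $Y_P$. Lift a geodesic to $\widehat Y$ and push it out of the meshes, as in Lemma 7.2. This gives a word for $g$ whose weight is at most a constant times that distance. Hence $P\to H$ is injective, and part 1 holds.

## 9. The Lower Bound

Give the outer word $\sigma^+_m$ the *value* $(Km)^\beta$; in particular, base words have value 1. Give every other face word of scale $m$ the value $m^\beta$. The renamings (T2) and (T3) preserve values. Also:

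$(**)$ In each mesh of a graph $Y(\omega)$, the value of any face is at most the sum of the values of the other faces.

For the outer face of $\sigma^+$ this is an equality, because there are exactly $\Lambda=K^\beta$ inner faces.

For $A\ge0$, let $P_A$ be obtained by omitting from the presentation of $P$ the instances of cost greater than $A$. Construct $Y_{P_A}$ as in Section 6, with the same alphabet and with meshes only for the remaining instances. Lemmas 6.1 and 6.2 hold for it with the same proofs.

Let $H_A$ be obtained from $G(Y_{P_A})$ by adjoining the transducers (T1). By (G4) and Lemmas 4.3 and 7.1, $P_A$ embeds in $H_A$. Likewise, the subgroup $\langle\mathcal B^0_\tau\rangle$ of $H_A$ is presented by the blank $\tau$-words of value at most $A$.

**Lemma 9.1.** *Let $\Delta$ be a diagram over $\mathcal P$ with boundary label $v$ and with at most $A$ cells labelled by base words.*

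*(a) If $v$ is a word in the generators of $H_A$, then $v=1$ in $H_A$. In particular, if $v$ is a $\mathcal B_\tau^0$-word, it is a consequence of the blank $\tau$-words of value at most $A$.*

*(b) If $v$ is a word in the alphabet of a face of some $Y(\omega)$, then it is a consequence of the words of that face of value at most $A$.*

**Proof.** We use induction on the number of cells of types (T2) and (T3). Their stable letters do not occur on the boundary, so these cells form disjoint annuli. Consider the outermost annuli. Let $v_i$ be the outer label of the $i$-th one, and let $A_i$ be the number of base cells inside it.

The induction hypothesis applies to the diagram inside the annulus. Renamings preserve values, so $v_i$ is a consequence of words of value at most $A_i$. These are words of a single face $c_i$ of some $Y(\omega)$, or blank $\tau$-words for a single $\tau$.

Add to the list of the $v_i$ the label of each base cell outside the annuli, with $A_i=1$. Then $\sum A_i\le A$. The word $v$ is a consequence of the $v_i$, the relations (T1), and the words $[r]$ for extra relators $r$. Each of these words is written either in the generators of $H_A$ or in the alphabet of a single graph $Y(\omega)$.

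For (a), kill all letters other than the generators of $H_A$. The surviving words of the list are trivial in $H_A$, and hence so is $v$.

For (b), kill all letters outside the alphabet of $Y(\omega)$. For each face $c$ of $Y(\omega)$, put $A(c)=\sum_{c_i=c}A_i$. Let $\mathcal F$ consist, for all $c$, of the words of $c$ of value at most $A(c)$. Then $v$ is a consequence of $\mathcal F$, and Lemma 5.2 applies. Each word supplied by that lemma has value at most $\sum_cA(c)\le A$, either by the definition of $\mathcal F$ or by $(**)$. $\Box$

If $[w]$ has area $A$, then $[w]=1$ in $H_A$ by (a), so $w=1$ in $P_A$. This completes the proof of Proposition 6.1. $\Box$

## 10. Proof of Theorem 1.3

Choose a rational $\beta$ with $2<\beta<2\alpha$, and put $\theta=\beta/\alpha$. Choose a power $K$ of 2 such that $\Lambda=K^\beta$ is a power of 2 and $\Lambda\ge10^5K^2$. Apply Lemma 3.1 with $\Sigma=X^{\pm1}$, and identify the colours with elements of a finite field $\mathbb F$ of odd order.

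We define a schematic presentation with symbols $E$, $R$, $g_1,\dots,g_{20}$ and $h_1,\dots,h_{20}$. The generator $E(u)$ will represent the word $\bar u$. The four arguments of $R$ are the bottom, left, right and top sides of a square. Call such a generator *true* if that square can be tiled, and *false* otherwise.

Assign a variable to each edge of a $K\times K$ grid, and let $\boldsymbol\xi$ be the tuple of these variables. Let $R_1,\dots,R_{K^2}$ be the $R$-expressions of the small squares. Let $R_0$ be that of the large square, so its arguments are concatenations of $K$ distinct variables. The schemes are
$$E(\xi_1\cdots\xi_K)=E(\xi_1)\cdots E(\xi_K),\tag{2}$$
$$R_0=\prod_{i=1}^{20}g_i(\boldsymbol\xi)\,R_1\cdots R_{K^2}\,g_i(\boldsymbol\xi)^{-1},\tag{3}$$
$$E(\xi)=\prod_{i=1}^{20}h_i(\xi)\,R(\xi,\mathsf l,\mathsf r,\mathsf t)\,h_i(\xi)^{-1}.\tag{4}$$
The extra relators are the true $R$-generators of scale 1, the words $E(x)E(x^{-1})$ for $x\in X$, and $E(c)$ for $c\in\mathbb F\setminus X^{\pm1}$.

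Let $P$ be the resulting group, and identify $x$ with $E(x)$. We call the generators $g_i(\cdot)$ and $h_i(\cdot)$ *conjugators*. Each occurs in just one instance. Put $Q=G*F$, where $F$ is free on the false generators. Words in the generators $E$ and $R$ are evaluated in $Q$ by sending $E(u)$ to $\bar u$ and true generators to 1.

**Lemma 10.1.** *A word in the generators $E,R$ that is trivial in $Q$ is trivial in $P$. If it has weight $n$ and $f$ is as in Theorem 1.3, its cost is $O(f(n))$.*

**Proof.** A true generator of scale $m$ is trivial at cost at most $m^\beta$. This follows by induction from (3), since a tiling of the large square gives tilings of the small ones, and $1+20K^2\le K^\beta$. Similarly, (2) gives $E(u)=\bar u$ at cost at most $m^\beta$.

Hence, by (4), if $u$ is tileable then $\bar u=1$ at cost at most $22m^\beta$. By Lemma 3.1(b), each nonempty $r\in\mathcal L$ is trivial at cost
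$$O\big((t(r)+|r|^2)^{\beta/\theta}\big),$$
which is a constant times its price.

Given a word of weight $n$, delete the true generators and expand the $E$-generators. This costs $O(n^\beta)$. The result is trivial in the free product $G*F$. So it can be erased by free cancellations and by deleting $X$-words that are trivial in $G$ and have total length at most $n$. It remains to use the superadditivity of $f$. $\Box$

**Lemma 10.2.** *The group $G$ embeds in $P$, and a word of weight $n$ representing an element of $G$ equals an $X$-word of length $O(n)$. Every trivial word of weight $n$ has cost $O(f(K^2n))$.*

**Proof.** Each instance of (3) or (4) has the form
$$a^{-1}\prod_{i=1}^{20}g_iUg_i^{-1},\tag{5}$$
where the $g_i$ are its conjugators and $U$ is a positive word in $R$-generators. If all these generators are true, then $U=a=1$ in $Q$; for (4) this is Lemma 3.1(a). Otherwise $U$ has infinite order in $Q$.

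By Lemma 10.1, $P$ is therefore the quotient of the free product of $Q$ and the infinite cyclic groups on the conjugators by the relators (5) with $U\ne1$.

Such a relator has 60 or 61 syllables. Any three consecutive syllables of a relator or its inverse, read cyclically, determine the relator, the sign and the position. This follows by inspection, using $U\ne U^{-1}$. So pieces have at most four syllables, and the condition $C'(1/12)$ over free products holds.

By Greendlinger's lemma for free products [LS, Theorem V.9.3], the normal form of a nontrivial element of the kernel contains more than three quarters of a relator. In particular, $Q$ embeds in $P$. Discarding the two end syllables, we see that this normal form contains, as consecutive whole interior syllables, all but at most 17 syllables of a cyclic shift of a relator or its inverse.

Define the *norm* of a word as its weight, with each conjugator counted $K^2$ times. In an instance of scale $m$, each conjugator has norm $K^2m$, and $U$ and $a$ have norm at most $K^2m$. We reduce a trivial word by two kinds of steps.

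First, cancel adjacent inverse conjugators and delete subwords in $E,R$ that are trivial in $Q$. If the norm drops by $d$, the cost is $O(f(d))$ by Lemma 10.1.

When this is no longer possible, the word is in normal form. If it is nonempty, replace the part of a relator found above by the inverse of the remaining part. This removes at least 23 conjugators and some subwords $v_i$ in $E,R$, and inserts at most 17 syllables. So the norm drops by
$$d\ge6K^2m+\sum_i\operatorname{weight}(v_i).$$
The step uses one instance of cost $m^\beta$ and a bounded number of equalities in $Q$, each of weight at most $d$. Its cost is again $O(f(d))$.

The drops add up to at most $K^2n$, so the total cost is $O(f(K^2n))$.

Finally, suppose that $w$ represents $g\in G$. Apply Greendlinger's lemma to $wg^{-1}$. Its interior syllables belong to $w$, so the same steps reduce $w$ to a word in $E,R$ of norm at most $K^2n$. Projecting $Q$ onto $G$ gives $|g|_X\le K^2n$. $\Box$

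Let $H$ be given by Proposition 6.1. We add the letters $x\in X$ to its generators, with relations $x=[E(x)]$. The area of an $X$-word $w$ is then at least the area of $[w]$ over $\mathcal P$. Lemma 10.2 and parts 1 and 2 of the proposition show that $G$ is undistorted in $H$ and that $\delta_H\preceq f$.

Now let an $X$-word $w$ have area $A$ in $H$. By part 3 of the proposition, $w$ is trivial in the group obtained by omitting from the presentation of $P$ the instances of (4) of cost greater than $A$. The proofs of Lemmas 10.1 and 10.2 show that this group contains
$$\langle X\mid \bar u:\ u\text{ is a tileable string of scale }m,\ m^\beta\le A\rangle .$$
By Lemma 3.1(a), each nonempty relator $\bar u$ here belongs to $\mathcal L$ and satisfies $t(\bar u)^\alpha\le m^{\theta\alpha}=m^\beta\le A$. Theorem 1.3 is proved. $\Box$

## 11. Proofs of Theorems 1.1 and 1.2

**Proof of Theorem 1.1.** Let $\mathcal L$ be the set of all words trivial in $G$, and choose a rational $\alpha\in(1,1+\varepsilon]$. Every trivial word is itself a relator. For a suitable $C$, its price is bounded by the superadditive function $f(n)=CT(Cn)^\alpha$. Apply Theorem 1.3. $\Box$

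**Proof of Theorem 1.2.** The inclusion $\mathcal D\subseteq\mathcal T$ is the result of [SBR] quoted in Section 1.

Let $M$ be a one-tape machine with time function $T\succeq n^2$, and let $f\succeq T^\alpha$ be superadditive. For each word $u$ accepted by $M$, put
$$r_u=\kappa_1u^{(1)}\kappa_2u^{(2)}\cdots\kappa_{20}u^{(20)},$$
where the $u^{(i)}$ are copies of $u$ in disjoint alphabets. Let $G$ be defined by these relators.

A one-tape machine accepts them as follows. In quadratic time it checks the form of the input and erases everything except one copy of $u$. Then it runs $M$. Thus
$$t_M(u)\le t(r_u)\le t_M(u)+O(|r_u|^2),$$
and the price of $r_u$ is at most $Cf(C|r_u|)$.

Pieces of $r_u$ have length at most $2|u|+1$, so the presentation satisfies $C'(1/10)$. By Greendlinger's lemma, Dehn's algorithm erases a trivial word of length $n$ using relators of total length at most $5n/2$. Their total price is at most $Cf(3Cn)$. So the group $H$ of Theorem 1.3 satisfies $\delta_H\preceq f$.

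Now take an accepted word $u$ with $|u|\le n$ and $t_M(u)=T(n)$. By Greendlinger's lemma, $r_u$ is not a consequence of the other relators. By part 2 of Theorem 1.3, its area in $H$ is at least $T(n)^\alpha$. Its length is at most $20(n+1)$. Therefore
$$T^\alpha\preceq\delta_H\preceq f .$$
If $T^\alpha$ is equivalent to a superadditive function, we take that function as $f$ and conclude that $\delta_H$ is equivalent to $T^\alpha$. $\Box$

In general one can take $f(n)=nT(n)^\alpha$, which is always superadditive. This gives the bounds $T^\alpha\preceq\delta_H\preceq nT^\alpha$ stated in Section 1.
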